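\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks, citecolor=red, linkcolor=red]{hyperref}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\Af{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\LL{\mathbb{L}}
\def\Gm{\mathbb{G}_m}
\def\HZ{H\mathbb{Z}}
\def\Ztr{\mathbb{Z}_{\mathrm{tr}}}
\def\one{\mathbf{1}}
\def\cdh{\mathrm{cdh}}
\def\Sch{\mathrm{Sch}}
\def\SH{\mathrm{SH}}
\def\uSH{\underline{\mathrm{SH}}}
\def\DM{\mathrm{DM}}
\def\uDM{\underline{\mathrm{DM}}}
\def\uDMe{\underline{\mathrm{DM}}^{\mathrm{eff}}}
\def\Mod{\mathrm{Mod}}
\def\Hom{\mathrm{Hom}}
\def\uHom{\underline{\mathrm{Hom}}}
\def\map{\mathrm{map}}
\def\Hh{\mathcal{H}}
\def\Pp{\mathcal{P}}
\def\Dd{\mathcal{D}}
\def\sg{\sigma}
\def\eps{\epsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
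\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\title{Gabriel-Morita theory for integral cdh motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}We prove that over any separated noetherian scheme of finite dimension the category of cdh motives with integer coefficients, defined by relative cycles, is the category of modules over the zero slice of the motivic sphere. It therefore has the six operations, and the $\Af^1$-invariant motivic cohomology of singular schemes is computed by cycles. Comparisons of this kind were known after inverting the residue characteristics. The proof goes through the linear approximation of the monad which adds transfers.\end{abstract}

\maketitle

\section*{Introduction}

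Dold and Thom obtained the Eilenberg-MacLane spaces as spaces of zero-cycles on spheres. Voevodsky's motives follow the same pattern, starting from the relative cycles of Suslin-Voevodsky \cite{SV}, and R\"ondigs-\O stv\ae r \cite{RO} proved that over a field of characteristic zero they are the modules over motivic cohomology. Our aim is to establish this description over a general base and with integer coefficients.

Over a noetherian scheme $S$ of finite dimension there are two constructions to compare. The first is the category of modules over Spitzweck's ring spectrum $\HZ_S$ \cite{Sp}, which Bachmann-Elmanto-Morrow \cite{BEM} have identified with the zero slice of the sphere. These categories have the six operations, but over a singular base their definition does not involve cycles. The second is the category $\DM_\cdh(S)$ of Cisinski-D\'eglise \cite{CD15}, which is built from cdh sheaves with transfers. Here cycles are present from the start and the difficulty lies in the localisation property. The problem of having both features at once with integer coefficients is raised in the introduction of \cite{CD19} and goes back to Voevodsky's base change conjecture \cite[Conjecture 17]{V02}.

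The two constructions agree for schemes over a field once the characteristic exponent is inverted. This is due to Hoyois-Kelly-\O stv\ae r \cite{HKO} for perfect fields and to Cisinski-D\'eglise \cite[Theorem 5.1]{CD15} in general. Zhang \cite{Zh} has recently obtained a comparison in mixed characteristic, even for the Nisnevich topology, provided all residue characteristics are invertible in the coefficients. At the characteristic, Bachmann-Hopkins \cite{BH} have determined the motivic Steenrod algebra by a method designed to avoid cycles and the inseparability phenomena attached to them.

Our main result, Theorem \ref{main}, is a symmetric monoidal equivalence
$$\Mod_{\HZ_S}(\SH(S))\simeq\DM_\cdh(S),$$
compatible with base change, in which no prime is inverted. In particular $\DM_\cdh$ has the localisation property and the six operations, and the cdh form of Voevodsky's conjecture holds. We make no claim about its Nisnevich form.

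The guiding idea is taken from Berger-Ratkovic \cite{BR}. A strong monad $T$ has a \emph{linear approximation} $\lambda:-\otimes T(\one)\to T$, and its algebras are the $T(\one)$-modules as soon as its \emph{strength} is invertible. For the monad which adds transfers this criterion is also the one used in \cite{RO,EK}, where it is verified by resolution of singularities or by alterations. Two tasks result: to invert $\lambda$, and to identify the ring $T(\one)$. The second is the harder one.

Both rest on the observation that the cycles on a proper scheme form a \emph{valuative} sheaf, i.e. a sheaf which does not distinguish a valuation ring from its field of fractions. This yields an Alexander duality for arbitrary closed subschemes of $(\PP^1)^d$, and it reduces the identification of $T(\one)$ to schemes over a field. In characteristic $p$, logarithmic forms split $\HZ/p$ off $T(\one)/p$, and we kill the complement by an induction on its cohomology with finite supports. The induction needs an integral cancellation theorem over singular bases. We derive it from a second strength, carried by the functor of relative one-cycles.

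Here is the plan of the text.\vspace{1ex}

Section \ref{linear} fixes the categories in which we work and describes the monad of transfers together with its linear approximation.

Section \ref{valuative} is about valuative sheaves. We deduce from their basic property that the linear approximation is invertible and that Alexander duality holds.

Section \ref{central} identifies $T(\one)$ with $\HZ$. As an application we obtain cycle complexes for the motivic cohomology of \cite{BEM}.

Section \ref{cancel} proves the cancellation theorem needed in Section \ref{central}. It depends only on Section \ref{linear}.\vspace{1ex}

{\bf Terminology.} A \emph{base} is a separated noetherian scheme of finite dimension, and $\Sch_S$ is the category of separated $S$-schemes of finite type. A \emph{modification} of an integral scheme is a proper birational map with integral source. A \emph{valuation ring over $S$} is a henselian valuation ring $V$ of finite rank, possibly a field, with a map $\Spec V\to S$. Its field of fractions is always denoted $K$.

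Categories of sheaves and spectra are stable $\infty$-categories. We write $\map$ for mapping spectra, $\Hom$ for their $\pi_0$ and $\uHom$ for internal homs. A scheme $X$ also stands for the suspension spectrum of $X_+$, and $X/Y$ is the cofibre of $Y\to X$. We put $\LL=\PP^1/\infty$.

\section{Transfers and their linear approximation}\label{linear}

This section collects the standard material we need. It is essential to work with all schemes of finite type over the base, since the supports of the cycles occurring later are singular.

\subsection{Sheaves for the cdh topology}\label{site}

A presheaf of spectra on $\Sch_S$ is a cdh sheaf precisely when it vanishes on the empty scheme and takes Nisnevich squares and abstract blow-up squares to cartesian squares \cite{V10b}. Sheaves are therefore closed under colimits of presheaves. The reflection onto the category $\Hh(S)$ of $\Af^1$-invariant sheaves is
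$$L=C_*L_\cdh,\qquad C_*F(X)=|F(X\times\Delta^\bullet)|.$$

We extend a presheaf to an $S$-scheme $X$ which is not of finite type by taking the colimit of its values on the objects of $\Sch_S$ under $X$. This extension computes inverse images along maps of bases. It commutes with $L$ and with $\uHom(Y,-)$ for $Y$ in $\Sch_S$. The values $F(V)$ on valuation rings are the \emph{stalks} of $F$. They are unchanged by sheafification, commute with tensor products, and detect equivalences of sheaves \cite{GK,EHIK}.

Inverting $\LL$ in $\Hh(S)$ gives the category $\uSH(S)$, which is compactly generated by the $X\otimes\LL^n$. If an object $B$ is presented by levels $F_n$ and structure maps $F_n\otimes\LL\to F_{n+1}$, then
\begin{equation}\label{spectrify}\Omega^\infty(B\otimes\LL^n)=\colim_m\uHom(\LL^m,LF_{n+m}).\end{equation}
For every map $f$ in $\Sch_S$ the functor $f^*$ has a left adjoint $f_\sharp$, which satisfies base change and the projection formula.

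The usual stable motivic category $\SH(S)$ embeds fully faithfully into $\uSH(S)$ \cite{Ci,Kh}. The embedding preserves colimits, tensor products and inverse images, and we omit it from the notation. Its right adjoint will be called \emph{restriction to smooth schemes}.

\subsection{Relative cycles}

For $Y$ in $\Sch_S$ and $r\geq0$, let $z(Y,r)(X)$ be the group of equidimensional, universally integral relative $r$-cycles on $X\times_SY$ over $X$. Let $c(Y,r)(X)$ be the subgroup of cycles whose support is proper over $X$. These are the presheaves $z_{equi}$ and $c_{equi}$ of \cite{SV}. We put $\Ztr(Y)=c(Y,0)$.

\begin{lem}[cf. \cite{SV}, Section 4.2]\label{stalks}Let $Y$ be an object of $\Sch_S$.
\begin{itemize}
\item[(a)]The stalk $z(Y,r)(V)$ is the group of $r$-cycles on $Y_K$. The subgroup $c(Y,r)(V)$ is generated by the subvarieties whose closure in $Y_V$ is proper over $V$.
\item[(b)]For $X$ integral, the colimit of $\Ztr(Y)(X')$ over the modifications $X'$ of $X$ is free on the closed points of $Y_{k(X)}$ whose closure in $X\times_SY$ is proper over $X$.
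\end{itemize}\end{lem}

\begin{proof}A relative cycle over an integral scheme is determined by its generic fibre. Conversely, the closure of a closed subscheme of the generic fibre becomes flat after a modification \cite{RG}, and a flat equidimensional subscheme defines a relative cycle. This proves (b). It also proves (a), because the stalk is a colimit over the integral schemes dominated by $\Spec V$, and $\Spec V$ lifts to their modifications.\end{proof}

\subsection{The monad of transfers}\label{monad}

Let $\Pp(S)$ be the derived category of presheaves with transfers on $\Sch_S$. Its localisation at the two kinds of squares and at the projections $X\times\Af^1\to X$ is denoted $\uDMe(S)$, and inverting $\LL$ gives $\uDM(S)$. The image of $\Ztr(X)$ is written $M(X)$. By definition \cite{CD15}, the category $\DM_\cdh(S)$ is the localising subcategory of $\uDM(S)$ generated by the $M(X)\otimes\LL^n$ with $X$ smooth over $S$ and $n\in\ZZ$.

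There is an adjunction $\gamma^*:\uSH(S)\rightleftarrows\uDM(S):\gamma_*$ whose left adjoint is symmetric monoidal and takes $X$ to $M(X)$. The cdh topology is compatible with transfers \cite[Section 10.4]{CD19}. Hence forgetting transfers commutes with $L$, and $\gamma_*$ is conservative, preserves colimits and is computed levelwise.

The monad $T=\gamma_*\gamma^*$ is lax monoidal, and so carries a strength $A\otimes T(B)\to T(A\otimes B)$. Its value at the unit is a commutative ring spectrum
$$E=E_S=T(\one),$$
with levels $\Ztr(\LL^n)$. As a $\Gm$-spectrum it has the levels $\Ztr(\Gm^{\wedge n})$. The strength at $B=\one$ is the linear approximation $\lambda_A:A\otimes E\to T(A)$ of \cite{BR}. It is the unit, at the free module on $A$, of an adjunction
$$\lambda_!:\Mod_E(\uSH(S))\rightleftarrows\uDM(S):\lambda^*$$
with symmetric monoidal left adjoint.

\begin{lem}\label{immersion}The spectrum $E$ commutes with inverse images along maps of bases, so that $\lambda_!$ commutes with the functors $f^*$ and $f_\sharp$. For every immersion $X\to S$ the map $\lambda_X$ is invertible.\end{lem}

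\begin{proof}The first assertion holds on the stalks of each level by Lemma \ref{stalks}(a). For the second it suffices to show that $X\otimes\Ztr(Y)\to\Ztr(X\times_SY)$ is invertible on stalks. If $\Spec V$ maps into $X$, both stalks are $\Ztr(Y)(V)$. Otherwise both vanish, because a proper $V$-scheme with nonempty generic fibre surjects onto $\Spec V$.\end{proof}

Inverse images in $\uSH$ are mere restrictions, so the first assertion does not say that $E$ belongs to $\SH(S)$. That it does is part of Theorem \ref{main}.

\section{Valuative sheaves}\label{valuative}

We now single out a class of sheaves for which cohomology with supports in a closed subscheme is computed by an extension by zero. This property takes over the role usually played by resolution of singularities in the proof of duality theorems.

\begin{defn}A presheaf of spectra $G$ is \emph{valuative} if $G(V)\to G(K)$ is invertible for every valuation ring $V$ over $S$.

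An object of $\Hh(S)$ (resp. $\uSH(S)$) is \emph{valuative} if it lies in the localising subcategory generated by the $LG$ (resp. the $\Sigma^\infty LG\otimes\LL^n$, $n\in\ZZ$) for valuative presheaves $G$.\end{defn}

Valuative presheaves are stable under colimits, tensor products and inverse images. If $Y$ is proper over $S$, then $Y$ is valuative by the valuative criterion, and $\Ztr(Y)$ is valuative by Lemma \ref{stalks}(a). Hence $E$ is valuative, and so is every cellular spectrum.

\begin{prop}\label{support}Let $Z\subset S$ be closed with complement $U$, and let $F$ be a valuative object of $\Hh(S)$ or $\uSH(S)$. Then
$$\uHom(S/U,(S/Z)\otimes F)=0.$$
Equivalently, the functor $\uHom(S/U,-)$ inverts the map $Z\otimes F\to F$.\end{prop}

\begin{proof}The functor $\uHom(S/U,-)$ commutes with colimits, with $C_*$ and with the colimit (\ref{spectrify}). It therefore suffices to show that $G'\to\uHom(U,G')$ is invertible on stalks, where $G'$ is the sheaf associated with $(S/Z)\otimes G$ for a valuative presheaf $G$.

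If $\Spec V$ maps into $Z$, both stalks vanish. Otherwise the preimage of $U$ is the spectrum of a localisation $V'$ of $V$. This is again a henselian valuation ring with field of fractions $K$. The map on stalks is thus $G(V)\to G(V')$, and both sides equal $G(K)$.\end{proof}

\begin{cor}\label{points}A valuative object $F$ vanishes as soon as its inverse images to all residue fields of $S$ vanish.\end{cor}

\begin{proof}We may assume that $S$ is reduced and, by noetherian induction, that $F$ vanishes over every proper closed subset $Z$. Then $Z\otimes F=0$, and Proposition \ref{support} gives $F\simeq\uHom(U,F)$ for every nonempty open $U$. Let $U$ shrink to a generic point $\eta$. We find that the sections of $F$, or of any twist of $F$, over $X$ are its sections over $X_\eta$. These vanish by hypothesis.\end{proof}

\subsection{Duality for products of projective lines}\label{duality}

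Fix $d\geq0$ and let $\pi:P\to S$ be the projection of $P=(\PP^1_S)^d$. Let $\Delta$ be the diagonal of $P\times P$ and $\pi_1,\pi_2$ the two projections. In this subsection $\Dd(-)$ denotes either $\Mod_E(\uSH(-))$ or $\uDM(-)$, and in both cases $M(X)$ is the object attached to $X$.

We need two classical maps, both defined over $\ZZ$ and for the Nisnevich topology. For $d=1$, let $\eta:\LL\to M(P)$ be the inclusion of the reduced summand. Let
$$\kappa:M\big((P\times P)/(P\times P-\Delta)\big)\to\LL$$
be a lift of $c_1(\mathcal{O}(\Delta))$; it exists since $\mathcal{O}(\Delta)$ is trivial off the diagonal. For general $d$ take tensor powers. As $\mathcal{O}(\Delta)=\mathcal{O}(1,1)$ for $d=1$, we have:
\begin{equation}\label{kappa}\kappa\circ(1\otimes\eta)\text{ and }\kappa\circ(\eta\otimes1)\text{ are the projection }M(P)\otimes\LL^d\to\LL^d.\end{equation}

By Proposition \ref{support}, applied to $E$ over the base $P\times P$, the class $\kappa$ lifts uniquely to a map of $E$-modules $\tilde\kappa:M((P\times P)/(P\times P-\Delta))\to\Delta_\sharp\LL^d$ over that base. Forgetting the support gives a map $c:\one\to\Delta_\sharp\LL^d$. Its image under $\lambda_!$ is again denoted $c$. For $N$ in $\Dd(P)$ we obtain a natural map
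$$\eps_N:\pi^*\pi_\sharp N=\pi_{1\sharp}\pi_2^*N\xrightarrow{\ c\ }\pi_{1\sharp}(\pi_2^*N\otimes\Delta_\sharp\LL^d)=N\otimes\LL^d.$$
The next statement is modelled on the duality for projective space of Voevodsky, R\"ondigs and Ayoub (cf. \cite[Section 2.4]{CD19}), with Proposition \ref{support} in place of the localisation property.

\begin{prop}\label{ambi}For $A$ in $\Dd(S)$ and $N$ in $\Dd(P)$, the map
$$\Hom(A,\pi_\sharp N)\to\Hom(\pi^*A,N\otimes\LL^d),\qquad f\mapsto\eps_N\circ\pi^*f,$$
is bijective. These bijections are compatible with $\lambda_!$.\end{prop}

\begin{proof}Put $\eta_A=A\otimes\eta:A\otimes\LL^d\to\pi_\sharp\pi^*A$. Since $\LL$ is invertible, it suffices to check the triangle identities. Let $u_i$ be the endomorphism
$$\LL^d\xrightarrow{\pi^*\eta}\pi_{i\sharp}\one\xrightarrow{\pi_{i\sharp}c}\pi_{i\sharp}\Delta_\sharp\LL^d=\LL^d$$
in $\Dd(P)$. Base change and the projection formula give
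$$\eps_{\pi^*A}\circ\pi^*\eta_A=\pi^*A\otimes u_1,\qquad\pi_\sharp\eps_N\circ\eta_{\pi_\sharp N}=\pi_\sharp(N\otimes u_2).$$
Under the adjunction $(\pi_{i\sharp},\pi_i^*)$ the canonical map $\Delta_\sharp\LL^d\to\LL^d$ corresponds to the identity of $\LL^d$. Hence $\pi_{i\sharp}c$ corresponds to $\kappa$, and (\ref{kappa}) says that $u_i$ is the identity. The last assertion follows from Lemma \ref{immersion}.\end{proof}

\begin{prop}\label{strength}The linear approximation of $\,T$ is invertible, and $\lambda_!$ is an equivalence $\Mod_E(\uSH(S))\simeq\uDM(S)$.\end{prop}

\begin{proof}Call an $E$-module $N$ \emph{good} if $N\to\lambda^*\lambda_!N$ is invertible, i.e. if $\lambda_!$ is bijective on $\Hom(A,N)$ for all $A$. Good modules are stable under colimits, shifts and twists. By Proposition \ref{ambi} they are stable under $\pi_\sharp$.

If $X\to P$ is an immersion, the free module on $X$ is good over $P$ by Lemma \ref{immersion}. It is therefore good over $S$. Every object of $\Sch_S$ has a finite open cover by schemes admitting such an immersion for some $d$. Thus all modules are good and $\lambda_!$ is fully faithful. Its image contains the generators of $\uDM(S)$.\end{proof}

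For a closed subscheme $Z\subset P$, the product $(P-Z)\times Z$ misses the diagonal. Hence $\kappa$ restricts to a pairing
\begin{equation}\label{pairing}M(P/(P-Z))\otimes M(Z)\to\LL^d.\end{equation}

\begin{prop}[Alexander duality]\label{alexander}The pairing \emph{(\ref{pairing})} induces an equivalence $M(Z)\simeq\uHom(M(P/(P-Z)),\LL^d)$ in $\Dd(S)$.\end{prop}

\begin{proof}By Proposition \ref{strength} we may work with $E$-modules. Let $i:Z\to P$ be the inclusion, and regard $Q=M(P/(P-Z))$ as an object over $P$. For $A$ in $\Dd(S)$ we have
\begin{align*}\Hom(A,M(Z))&\cong\Hom(\pi^*A,i_\sharp\LL^d)\cong\Hom(\pi^*A\otimes Q,i_\sharp\LL^d)\\&\cong\Hom(\pi^*A\otimes Q,\LL^d)\cong\Hom(A\otimes\pi_\sharp Q,\LL^d).\end{align*}
The first bijection is Proposition \ref{ambi}. The second holds because $i_\sharp\LL^d$ vanishes over $P-Z$, and the third is Proposition \ref{support}. For $A=M(Z)$, the first two send the identity to the map induced by the restriction of $\tilde\kappa$ to $P\times Z$. The third replaces $\tilde\kappa$ by $\kappa$, which gives (\ref{pairing}).\end{proof}

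\section{Motivic Gabriel-Morita theory}\label{central}

It remains to identify the ring $E=T(\one)$. We construct a comparison map $\HZ\to E$, show that it is invertible modulo $p$ in characteristic $p$, and pass to mixed characteristic by Corollary \ref{points}.

Throughout the section we use Cancellation Theorem \ref{cancellation}, whose proof is postponed. It implies, for $Y$ proper over $S$, $X$ in $\Sch_S$ and $n\geq0$, that
\begin{equation}\label{loops}\Omega^\infty\gamma_*(M(Y)\otimes\LL^n)\simeq L\Ztr(Y\otimes\LL^n),\qquad\map(X\otimes\LL^{n+1},E)=0.\end{equation}

Recall that $\HZ_\ZZ$ is the zero slice of the sphere over $\ZZ$, and that $\HZ_S$ is its inverse image in $\SH(S)$. It represents the complexes $\ZZ(n)^{\Af}$ of \cite{BEM}.

\begin{lem}\label{unique}There is a map of commutative ring spectra $u:\HZ_S\to E_S$ compatible with inverse images. For every $S$ it is, up to homotopy, the only map compatible with the units. This uniqueness persists after inverting a prime.\end{lem}

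\begin{proof}By (\ref{loops}), the restriction of $E$ to smooth schemes is right orthogonal to the $1$-effective spectra. By compactness of the generators, so are its localisations. The fibre of $\one\to\HZ_S$ is $1$-effective, which gives uniqueness.

Over $\ZZ$, the effective cover of this restriction is a commutative ring and a zero slice. The zero slice functor is a symmetric monoidal localisation of the effective category, so $\HZ_\ZZ$ is initial among such rings. This defines $u$ over $\ZZ$, and then over $S$ by Lemma \ref{immersion}.\end{proof}

We denote by $C$ the cofibre of $u$.

\subsection{The logarithmic retraction}

In this subsection and the next, all bases are $\FF_p$-schemes. Let $\nu_n$ be the cdh sheaf associated with the logarithmic forms $\Omega^n_{\log}$. We use two known results.

\begin{itemize}
\item[(i)]There are natural multiplicative equivalences $\ZZ(n)^\Af/p\simeq R\Gamma_\cdh(-,\nu_n)[-n]$ \cite[Theorem 1.1(5)]{BEM}. So $\HZ/p$ is the $\Gm$-spectrum with levels $\nu_n$ whose structure maps multiply by $\dlog t$.
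\item[(ii)]For a valuation ring $V$ of characteristic $p$, the map $\dlog$ on symbols identifies $K_n(V)/p$ with $\nu_n(V)$, and $\nu_n(V)\to\nu_n(K)$ is injective (Kelly-Morrow \cite{KM}).
\end{itemize}
By (ii) we have a map of presheaves of graded rings $\dlog:K_*\to\nu_*$. Moreover, a section of $\nu_n$ is determined by its values at the points of the scheme. For a field, $\nu_n$ is generated by symbols by the Bloch-Kato-Gabber theorem.

\begin{prop}\label{retraction}The map $\HZ/p\to E/p$ has a retraction. Hence $E/p\to C/p$ has a section.\end{prop}

\begin{proof}Let $\alpha\in\Ztr(\Gm^n)(X)$, and let $\alpha_x=\sum m_w[w]$ be its inverse image at a point $x$ of $X$. We claim that there is a unique section $\theta(\alpha)\in\nu_n(X)$ such that, after any base change,
$$\theta(\alpha)_x=\sum m_w\dlog\tr_{k(w)/k(x)}\{t_1,\dots,t_n\}.$$
Here the $t_i$ are the coordinates of $\Gm^n$ and $\tr$ is the transfer in $K$-theory.

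Uniqueness follows from (ii), so that existence is a cdh-local question. By Lemma \ref{stalks}(a) and additivity we may assume that $\alpha$ is the cycle of a subscheme $W$ which is finite and flat over $X$. Then $\dlog\tr_{W/X}\{t_1,\dots,t_n\}$ has the required values, by base change and d\'evissage in the fibres.

The formula shows that $\theta$ is additive and natural, and that it vanishes on cycles along which some $t_i$ equals $1$. By the projection formula it commutes with the structure maps. As the levels of $E/p$ and $\HZ/p$ are sheaves of abelian groups, we obtain a map $\theta:E/p\to\HZ/p$.

The composite $\theta u$ is a family of endomorphisms of the $\nu_n$ which fixes $1\in\nu_0$ and commutes with multiplication by symbols. It is the identity on fields, and hence everywhere.\end{proof}

\subsection{Cohomology with finite supports}

Let $W\subset P=(\PP^1_S)^d$ be closed and finite over $S$. For $n\geq0$ we define an object of $\Hh(S)$ by
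$$C_n(W)=\Omega^\infty\uHom\big(P/(P-W),\,C/p\otimes\LL^{d+n}\big).$$
It depends only on the closed set $W$, takes disjoint unions to sums, and commutes with base change. By Propositions \ref{alexander} and \ref{retraction} and formula (\ref{loops}), the map $E\to C$ induces a \emph{split epimorphism}
\begin{equation}\label{split}r:L\Ztr(W\otimes\LL^n)/p\to C_n(W).\end{equation}

\begin{prop}\label{weightzero}We have $C_0(W)=0$ for all $S$, $d$ and $W$.\end{prop}

\begin{proof}We argue by induction on the maximal degree $\delta$ of the residue field extensions of $W\to S$. The case $\delta=0$ is that of empty $W$.

By (\ref{split}) the object $F=C_0(W)$ is valuative. Corollary \ref{points} and additivity reduce us to $S=\Spec k$ and $W=\Spec k'$, where $k'/k$ is a field extension of degree at most $\delta$. Put $G=\Ztr(W)$. The generator $[W]$ of $G(k)=\ZZ$ defines a map from the constant presheaf $\ZZ$ to $G$. Let $Q$ be its cofibre.

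We first show that $\map(Q,F)=0$. In the projective space of lines of the $k$-vector space $k'$, let $Y$ be the hypersurface on which the norm vanishes. For an extension $K/k$, the set $Y(K)$ is nonempty precisely when $k'\otimes_kK$ is not a field. This has two consequences.

On one hand, all residue field extensions of $W_Y\to Y$ have degree less than $\delta$. So $F$ vanishes on $\Sch_Y$ by induction. On the other hand, if $Y(V)=Y(K)$ is empty, then $G(V)$ is generated by $[W]$ and $Q(V)=0$. Hence the augmentation $|Y^{\bullet+1}|\otimes Q\to Q$ is invertible on stalks. It follows that
$$\map(Q,F)=\lim\map(Y^{\bullet+1}\otimes Q,F)=0.$$

Thus $r$ is determined by its restriction to the constant presheaf $\ZZ/p$. This restriction is the reduction modulo $p$ of the map of spectra
$$\ZZ=G(k)\to\map(P/(P-W),E\otimes\LL^d)\to\map(P/(P-W),C\otimes\LL^d),$$
in which the first arrow is induced by the pairing (\ref{pairing}).

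Now the pairing is already defined for Nisnevich sheaves with transfers on $\Sch_k$. Since $P$ and $P-W$ are smooth, the first arrow factors through the cohomology of $P/(P-W)$ with coefficients in Voevodsky's Eilenberg-MacLane spectrum over $k$, cf. \cite[Section 11.1]{CD19}. That spectrum is $\HZ_k$, by \cite[Theorem 10.5.1]{Le} over $\FF_p$ and essentially smooth base change. Its canonical map to $E$ preserves units, and so equals $u$ by Lemma \ref{unique}. The composite above is therefore null. Hence the split epimorphism $r$ is null, and $F=0$.\end{proof}

The homotopy in the next proof is Suslin's rational contraction \cite{Su03}. It was used by Bachmann-Fasel \cite{BF} to prove effectivity over perfect fields.

\begin{prop}\label{allweights}We have $C_n(W)=0$ for all $S$, $d$, $W$ and $n\geq0$. In particular $C/p=0$.\end{prop}

\begin{proof}We argue by induction on $n$, starting from Proposition \ref{weightzero}. Let $n\geq1$ and $F=C_n(W)$. Let $X$ be in $\Sch_S$, and let $D\subset\PP^1_X$ be closed and finite over $X$. The fibre of $F(\PP^1_X)\to F(\PP^1_X-D)$ is the value at $X$ of $C_{n-1}(W_X\times_XD)$, formed in $(\PP^1_X)^{d+1}$. It vanishes by induction. Adding the section at infinity to $D$, we obtain
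\begin{equation}\label{birational}F(X)\simeq F(\Af^1_X)\simeq F(\Af^1_X-D).\end{equation}

For any presheaf $H$ put $\hat H(X)=\colim_DH(\Af^1_X-D)$, where $D$ runs through the subsets as above which miss the sections $0$ and $1$. These sections give natural retractions $i_0,i_1$ of $H\to\hat H$. By (\ref{birational}) the map $F\to\hat F$ is invertible, so that $i_0\simeq i_1$ on $\hat F$.

Now let $Y=W\times\Gm^{n-1}$ and $H=\Ztr(Y\times\Gm)/\Ztr(Y\times\{1\})$. Write $t$ for the last coordinate. For a cycle $\beta\in\Ztr(Y\times\Gm)(X)$, let $D$ be the image of its support in $\PP^1_X$ under $1/(1-t)$. This set is finite over $X$ and misses $0$ and $1$. Let $s$ be the coordinate on $\Af^1_X$. The direct image of $\beta\times\Af^1$ along $t\mapsto st+1-s$ is then a finite cycle on $Y\times\Gm$ over $\Af^1_X-D$.

This defines a map $h:H\to\hat H$ with $i_1h=1$ and $i_0h=0$. Hence any map $\phi$ from $H$ to a shift of $F$ satisfies
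$$\phi=i_1\hat\phi h=i_0\hat\phi h=0.$$
The source of (\ref{split}) is a retract of a shift of $LH/p$. So $r$ is null and $F=0$.

For the last assertion take $d=0$ and $W=S$. We get $\Omega^\infty(C/p\otimes\LL^n)=0$ for all $n\geq0$.\end{proof}

\subsection{The comparison theorem}

We return to arbitrary bases.

\begin{thm}\label{main}For every base $S$ the map $u:\HZ_S\to E_S=T(\one)$ is invertible. The linear approximation of $\,T$ induces symmetric monoidal equivalences
$$\Mod_{\HZ_S}(\uSH(S))\simeq\uDM(S)\quad\text{and}\quad\Mod_{\HZ_S}(\SH(S))\simeq\DM_\cdh(S),$$
which commute with inverse images and take the free module on $X$ to $M(X)$.\end{thm}

\begin{proof}Let $k$ be a prime field of characteristic exponent $p$. Cisinski-D\'eglise \cite[Theorem 5.1]{CD15} show that, for every base $X$ over $k$, the canonical functor from $\HZ_X[1/p]$-modules to $\DM_\cdh(X,\ZZ[1/p])$ is an equivalence. Thus the restriction of $E_X[1/p]$ to smooth $X$-schemes is equivalent to $\HZ_X[1/p]$, compatibly with the units. By Lemma \ref{unique} this equivalence is $u[1/p]$. As $X$ is arbitrary, $C[1/p]=0$ in $\uSH(k)$.

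For $k=\QQ$ this says that $C=0$. For $k=\FF_p$ we also have $C/p=0$ by Proposition \ref{allweights}, and so again $C=0$.

Over $\ZZ$, Bachmann-Hopkins \cite{BH} have established the Hopkins-Morel equivalence $\HZ\simeq\mathrm{MGL}/(t_1,t_2,\dots)$, the $t_i$ being generators of the Lazard ring. Since $\mathrm{MGL}$ is cellular \cite{DI}, the spectrum $\HZ$ is cellular and hence valuative. As $E$ is valuative, so is $C$. Corollary \ref{points} now gives $C=0$ over $\ZZ$, and hence over every base.

The first equivalence follows from Proposition \ref{strength}. The category $\Mod_{\HZ_S}(\SH(S))$ embeds into $\Mod_{\HZ_S}(\uSH(S))$ as the localising subcategory generated by the twisted free modules on smooth schemes, cf. Section \ref{site}. This subcategory corresponds to $\DM_\cdh(S)$ by definition.\end{proof}

\begin{rem}The external inputs play different roles. The theorem of Cisinski-D\'eglise is used only away from the characteristic. At the characteristic the proof involves neither resolution of singularities nor alterations. The theorem of Bachmann-Hopkins serves only to show that $\HZ$ is valuative, and is not needed for bases over a field.\end{rem}

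\begin{cor}The categories $\DM_\cdh(S)$ with integer coefficients have the localisation property and carry the six operations.\end{cor}

\begin{proof}This holds for $\HZ$-modules, cf. \cite[Corollary 9.10]{BEM}.\end{proof}

\subsection{Extending a theorem of Friedlander and Voevodsky}

Over a field admitting resolution of singularities, Friedlander-Voevodsky \cite{FV} describe the motivic cohomology and homology of singular varieties by cdh sheaves of cycles. We obtain a description of this kind over every base.

\begin{cor}For every base $S$ and $n\geq0$ there is a natural equivalence
$$\ZZ(n)^\Af(S)\simeq\big|R\Gamma_\cdh(\Delta^\bullet_S,\Ztr(\Gm^{\wedge n}))\big|[-n].$$
For every closed subscheme $Z$ of $P=(\PP^1_S)^d$, the motivic cohomology of $P$ with supports in $Z$ satisfies
$$H^{2d-i}_Z(P,\ZZ(d)^\Af)\cong\pi_i\big|R\Gamma_\cdh(\Delta^\bullet_S,\Ztr(Z))\big|\qquad(i\in\ZZ).$$\end{cor}

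\begin{proof}Combine Theorem \ref{main} with (\ref{loops}) and, for the second formula, with Proposition \ref{alexander}.\end{proof}

\section{One-cycles and cancellation}\label{cancel}

Voevodsky \cite{V10a} proves cancellation for presheaves over any base, and needs a perfect field to pass to motives. We keep his final symmetry argument but construct the inverse of the Tate twist differently, from relative one-cycles. These respect abstract blow-up squares but not Nisnevich squares. We therefore begin by showing that for proper schemes Nisnevich descent comes for free.

\subsection{Descent along blow-ups}

Let $\Pp_b(S)$ be the localisation of $\Pp(S)$ at the abstract blow-up squares and the projections $X\times\Af^1\to X$. It is symmetric monoidal, and $\uDMe(S)$ is a further localisation of it.

\begin{prop}\label{blowup}Let $Y$ be proper over $S$. The functor $\Pp_b(S)\to\uDMe(S)$ induces an equivalence on $\map(A,\Ztr(Y))$ for every $A$.\end{prop}

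\begin{proof}Let $G$ be the localisation of $\Ztr(Y)$ in $\Pp(S)$ at the abstract blow-up squares alone. Its localisation in $\Pp_b(S)$ is $C_*G$. It thus suffices to show that $G$ takes Nisnevich squares to cartesian squares.

For a presheaf $F$ and an integral scheme $X$, let $F\langle X\rangle$ be the colimit of $F(X')$ over the modifications of $X$. The functor $F\mapsto F\langle X\rangle$ preserves colimits. By Lemma \ref{stalks}(b) it takes $\Ztr$ of an abstract blow-up square to a cocartesian square. It therefore inverts $\Ztr(Y)\to G$. Hence $G\langle X\rangle$ is the group of zero-cycles on $Y_{k(X)}$, which depends only on the function field of $X$.

Let $N$ be a Nisnevich square over $X$. For $X'\to X$, let $\Phi(X')$ be the total fibre of $G(N\times_XX')$. We show $\Phi(X)=0$ by induction on $\dim X$. The functor $\Phi$ takes abstract blow-up squares to cartesian squares. By the induction hypothesis we may thus assume $X$ integral, and $\Phi(X)\simeq\Phi(X')$ for every modification $X'$. So $\Phi(X)=\Phi\langle X\rangle$.

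Let $U$ be a corner of $N$, with irreducible components $U_i$, and let $U'$ be a disjoint union of modifications of the $U_i$. By \cite{RG}, the strict transform of $U'$ is flat over some modification $X'$ of $X$. It is then flat, proper and birational over the \'etale $X'$-scheme $U\times_XX'$, and so isomorphic to it. The schemes $U\times_XX'$ are therefore cofinal among the $U'$, whence
$$\colim_{X'}G(U\times_XX')=\bigoplus_iG\langle U_i\rangle.$$
The right hand side depends only on the fibre of $U$ over the generic point of $X$. Over that point two parallel sides of $N$ are isomorphisms. Hence $\Phi\langle X\rangle=0$.\end{proof}

\subsection{Homotopy invariance}

The following is a relative form of Lawson's suspension theorem \cite{La}; over fields with resolution of singularities see \cite{FV}. The general position argument is in the spirit of Suslin \cite{Su00}.

We use the following fact \cite[Section 3]{V10a}. If a Cartier divisor meets the support of a relative one-cycle in a set with finite fibres, then the intersection is a relative zero-cycle, and its formation commutes with base change.

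\begin{prop}\label{lawson}For every $Y$ in $\Sch_S$, flat inverse image $q^*:z(Y,0)\to z(Y\times\Af^1,1)$ is inverted by $L$.\end{prop}

\begin{proof}For $Y'\subset Y$ closed, the sequence
\begin{equation}\label{exact}0\to z(Y',r)\to z(Y,r)\to z(Y-Y',r)\to0\end{equation}
is exact on stalks by Lemma \ref{stalks}(a). By noetherian induction we may thus assume that $Y$ is affine. We show that $C_*q^*$ is then a quasi-isomorphism at every valuation ring $V$.

We may assume that the residue field of $V$ is infinite. Indeed, if it is finite, a homology class of the cone which dies in the unramified $\ZZ_\ell$-extension of $V$ is killed by a power of $\ell$, by the transfer. This applies to two different primes $\ell$.

Let $t$ be the coordinate on $\Af^1$. For a function $g$ on $Y_V$, let $z^g\subset z(Y\times\Af^1,1)$ be the subpresheaf on $V$-schemes of those cycles whose support meets the graph $\{t=g\}$ with finite fibres. Intersection with the graph defines $\rho:z^g\to z(Y,0)$, and $\rho q^*=1$.

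For $\alpha\in z^g(X)$, consider the cycle $\alpha\times\Af^1$ on $Y\times\Af^1\times\Af^1$, with coordinates $t,t'$. Over $X\times\Af^1$, with parameter $s$, intersect it with the divisor
$$t-g=s(t'-g).$$
The intersection is proper in every fibre: for $s\neq0$ this is clear, and for $s=0$ it is the hypothesis on $\alpha$. By \cite[Section 3]{V10a}, now in relative dimension two, we get a relative one-cycle. The divisor is isomorphic to $Y\times\Af^1$ by means of $t'$, and under this isomorphism our cycle equals $\alpha$ at $s=1$ and $q^*\rho(\alpha)$ at $s=0$. Hence the inclusion of $C_*z^g(V)$ into $C_*z(Y\times\Af^1,1)(V)$ is chain homotopic to $q^*\rho$.

It remains to show that any finite set of chains lies in some $C_*z^g(V)$. Embed $Y_V$ into an affine space, and let $R$ be the affine space over $V$ of polynomials of degree at most $e$. Let $\Gamma\subset\Delta^m_V\times_VY_V\times\Af^1$ be a closed subscheme of finite presentation whose fibres over $\Delta^m_V$ have dimension at most one. The pairs $(g,x)$ for which $\Gamma_x\cap\{t=g\}$ is infinite form a constructible subset of $R\times_V\Delta^m_V$.

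Fix a geometric point $x$ and an irreducible curve in $\Gamma_x$. If the curve projects to a point of $Y$, it lies in no graph. Otherwise some coordinate $y$ is nonconstant on it, so that $1,y,\dots,y^e$ are linearly independent on it. The polynomials whose graph contains the curve then have codimension at least $e+1$.

The image in $R$ of our constructible set thus has codimension at least $e+1-m$ in every fibre over $\Spec V$. Take $e\geq m$. For each of the finitely many primes $\mathfrak p$ of $V$, choose a polynomial over $V/\mathfrak p$ with a unit coefficient which vanishes on the fibre of this image over $\mathfrak p$. Do so for each of the given chains. The residue field being infinite, there is a $g\in R(V)$ at which all these polynomials are units. This $g$ has the required property.\end{proof}

\subsection{The strength of one-cycles}

Put $\Lambda(Y)=c(Y,1)$. By \cite[Sections 3.6, 3.7]{SV} this is a presheaf with transfers, functorial in $Y$ for finite correspondences. We extend it to a colimit-preserving functor $\Lambda:\Pp(S)\to\uDMe(S)$. The external product of cycles gives it a strength
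$$\sg_{A,B}:\Lambda(A)\otimes B\to\Lambda(A\otimes B).$$
The external product with the one-cycle $[\PP^1]$ gives a natural map $j_A:A\to\Lambda(A\otimes\LL)$. Let $\tau$ be the symmetry of $\LL\otimes\LL$. For representable $A$, comparison of the two products of cycles shows that
\begin{equation}\label{swap}\sg_{A\otimes\LL,\LL}\circ(j_A\otimes\LL)=\Lambda(A\otimes\tau)\circ j_{A\otimes\LL}.\end{equation}

\begin{lem}\label{Lambda}The functor $\Lambda$ factors through $\Pp_b(S)$. The map $j_B$ is invertible for $B=\Ztr(Y)\otimes\LL^n$ with $Y$ proper and $n\geq0$.\end{lem}

\begin{proof}By Lemma \ref{stalks}(a), $\Lambda$ takes abstract blow-up squares to cocartesian squares. It inverts $Y\times\Af^1\to Y$, because the strength converts $\Af^1$-homotopies into $\Af^1$-homotopies. This proves the first assertion.

For the second we may assume $n=0$, as $\LL^n$ is a summand of $(\PP^1)^n$. By (\ref{exact}) the target of $j_B$ is $z(Y\times\Af^1,1)$, and $j_B$ is the map of Proposition \ref{lawson}.\end{proof}

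\begin{thm}[Cancellation]\label{cancellation}Let $A$ be a shift of $M(X)$ for $X$ in $\Sch_S$. Let $B=M(Y)\otimes\LL^n$ with $Y$ proper over $S$ and $n\geq0$. Then in $\uDMe(S)$:
\begin{enumerate}
\item[(a)]the map $\Hom(A,B)\to\Hom(A\otimes\LL,B\otimes\LL)$ is bijective;
\item[(b)]the group $\Hom(A\otimes\LL,\one)$ vanishes.
\end{enumerate}\end{thm}

\begin{proof}By Proposition \ref{blowup} these groups may be computed in $\Pp_b(S)$, where $\Lambda$, $\sg$ and $j$ are defined. The symmetry $\tau$ is the identity in $\uDMe(S)$, cf. \cite[Section 4]{V10a}. By Proposition \ref{blowup} it is also the identity in $\Pp_b(S)$.

Let $B'$ be either $\one$ or $B\otimes\LL$. By Lemma \ref{Lambda} we may define
$$v=j_{B'}^{-1}\circ\sg_{B',\LL}:\Lambda(B')\otimes\LL\to B'.$$
For $f:A\otimes\LL\to B'$ put $\tilde f=\Lambda(f)\circ j_A:A\to\Lambda(B')$. Naturality of $\sg$, formula (\ref{swap}) and naturality of $j$ give
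$$\sg_{B',\LL}\circ(\tilde f\otimes\LL)=\Lambda(f\otimes\LL)\circ j_{A\otimes\LL}=j_{B'}\circ f.$$
In other words,
\begin{equation}\label{recover}f=v\circ(\tilde f\otimes\LL).\end{equation}
For $B'=\one$ we have $\Lambda(B')=c(S,1)=0$, and (b) follows.

Let $B'=B\otimes\LL$. For $f=g\otimes\LL$ we have $\tilde f=j_B\circ g$, so the map in (a) is injective. Formula (\ref{recover}) also holds for summands of $A$. Applied to the identity of $B\otimes\LL$, it gives $v\circ(j_B\otimes\LL)=1$. For arbitrary $f$ write $\tilde f=j_B\circ g$, which is possible by Lemma \ref{Lambda}. Then (\ref{recover}) yields $f=g\otimes\LL$, so the map in (a) is surjective.\end{proof}

\end{document}
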